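\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{Compactness and existence of solutions to the $\sigma_k$-Nirenberg problem for $k<n/2$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a priori estimates and existence theorems for conformal metrics on $\Sn$ with prescribed $\sigma_k$-curvature when $2\le k<n/2$. The prescribed function need not be symmetric or close to a constant. The set of solutions is compact if the flatness orders of the function at its critical points of negative type exceed $\frac{n-2k}{2}$, and no two of them satisfy $\frac1\beta+\frac1{\beta'}=\frac{2}{n-2k}$. When all these sums are less than $\frac{2}{n-2k}$, we compute the total degree. In particular, the theorem of Bahri and Coron on $\mathbb S^3$ holds for the $\sigma_k$-curvature on $\mathbb S^{2k+1}$ for every $k$.

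These results extend theorems of Y.Y. Li and of C.C. Chen and C.S. Lin for $k=1$, and complement those of Y.Y. Li, L. Nguyen and B. Wang for $k\ge n/2$ and for axisymmetric solutions. No Kazdan--Warner identity is used, and the proofs apply to general concave curvature functions with no variational structure.
\end{abstract}

\section{Introduction}

On the unit sphere $(\Sn,g_0)$, $n\ge3$, the Nirenberg problem asks which functions are scalar curvatures of metrics conformal to $g_0$. Not all positive functions are, by Kazdan--Warner \cite{KW}. Escobar--Schoen \cite{ES} obtained solutions under symmetry, and Chang--Yang \cite{CY} for functions close to a constant. On $\mathbb S^3$, Bahri--Coron \cite{BC} proved existence for Morse functions under an index counting condition; see Chang--Gursky--Yang \cite{CGY} and Schoen--Zhang \cite{SZ} for the a priori estimates, and \cite{BCCH,Li96} for $\mathbb S^4$. In higher dimensions the answer depends on the order of flatness $\beta$ of the function at its critical points. Li \cite{Li95} proved compactness and existence for $n-2<\beta<n$. Chen--Lin \cite{CL01} extended the a priori estimates to orders above $\frac{n-2}{2}$, provided that no two of them satisfy $\frac1\beta+\frac1{\beta'}=\frac2{n-2}$.

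Let $A_g=\frac1{n-2}\big(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}g\big)$ be the Schouten tensor, and let $\lambda(A_g)$ be its eigenvalues with respect to $g$. Let $\sigma_k$ be the $k$-th elementary symmetric function and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. The curvatures $\sigma_k(\lambda(A_g))$ were introduced by Viaclovsky \cite{V}. The $\sigma_k$-Nirenberg problem is to solve
\be\label{eq:sk}
\sigma_k(\lambda(A_g))=\cK,\qquad \lambda(A_g)\in\Gamma_k,\qquad g=v^2g_0\quad\mbox{on }\Sn .
\ee
Chang--Han--Yang \cite{CHY} treated $k=2$, $n=4$, and Li--Nguyen--Wang \cite{LNW1} proved compactness and existence for all $k\ge n/2$. In that range the metrics have nonnegative Ricci curvature \cite{GVW}, and only one bubble can form. For $2\le k<n/2$ there may be many bubbles, joined by necks on which the equation degenerates. Here Li--Nguyen--Wang \cite{LNW2} analyzed the axisymmetric solutions, for which \eqref{eq:sk} is an ODE. To our knowledge, the problem has remained open for functions $\cK$ which are neither symmetric nor close to a constant. This is the case that we address.

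We work with a more general equation. Let $\Gamma\subset\R^n$ be an open convex symmetric cone with $\Gamma_n\subset\Gamma\subset\Gamma_1$. Let $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ be symmetric, concave and homogeneous of degree one, with
\[
f>0,\quad \pa_jf>0\quad\mbox{in }\Gamma,\qquad f=0\quad\mbox{on }\pa\Gamma,\qquad f(1,\dots,1)=1.
\]
As in Li--Nguyen \cite{LN1}, define $\mu\le n-1$ by $(-\mu,1,\dots,1)\in\pa\Gamma$. We assume throughout that $\mu>1$, and we set
\[
k:=\frac{n}{1+\mu}\in\Big[1,\frac n2\Big).
\]
This number need not be an integer. For $f=f_k:=(\sigma_k/\binom nk)^{1/k}$ on $\Gamma_k$ it is the integer $k$. The equation is
\be\label{eq:main}
F(g):=f(2\lambda(A_g))=K,\qquad \lambda(A_g)\in\Gamma,\qquad g=v^2g_0\quad\mbox{on }\Sn,
\ee
where $0<K\in C^{2,\alpha}(\Sn)$, $0<\alpha<1$. Note that $F(g_0)=1$, and that \eqref{eq:sk} is the case $f=f_k$, $K=2(\cK/\binom nk)^{1/k}$.

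Let $\varphi=\ln K$, let $\ud\omega$ be the probability measure on $\R^n$ proportional to $(1+|y|^2)^{-n}\ud y$, and let
\[
\cC=\{q\in\Sn:\nabla K(q)=0,\ \Delta K(q)\le0\}.
\]
At every $q\in\cC$ we impose two conditions of the kind used in \cite{Li95,CL01}.
\begin{itemize}
\item[(K1)] There is $Q_q\in C^1(\R^n)$, homogeneous of degree $\beta_q\in[2,n)$ and with $\nabla Q_q\ne0$ away from $0$, such that
$\nabla\varphi(x)=\nabla Q_q(x)+o(|x|^{\beta_q-1})$ in normal coordinates at $q$.
\item[(K2)] The function $h_q(\xi)=\int Q_q(\xi+y)\,\ud\omega(y)$ satisfies $|h_q|+|\nabla h_q|>0$ on $\R^n$.
\end{itemize}
Then $\cC$ is finite, and the critical set of each $h_q$ is compact. Put
\[
Z_q^-=\{\nabla h_q=0,\ h_q<0\},\qquad \cC^-=\{q\in\cC:Z_q^-\ne\emptyset\}.
\]
The points of $\cC^-$ are said to be of negative type. Let $d_q$ be the Brouwer degree of $\nabla h_q$ on a small neighborhood of $Z_q^-$.

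The standard example is $Q_q=\sum_jb_j|x_j|^{\beta_q}$ with all $b_j\ne0$ and $\sum_j b_j\ne0$. Here $\pa_jh_q$ has the sign of $b_j\xi_j$. So $q\in\cC^-$ exactly when $\sum_jb_j<0$, and then $d_q=(-1)^{\#\{j:\,b_j<0\}}$.

We call a pair of distinct points $q,q'\in\cC^-$
\[
\mbox{\emph{flat} if }\ \frac1{\beta_q}+\frac1{\beta_{q'}}<\frac2{n-2k},\qquad
\mbox{\emph{steep} if }\ \frac1{\beta_q}+\frac1{\beta_{q'}}>\frac2{n-2k}.
\]
When $f=f_k$, we also call the pair flat if
\be\label{eq:border}
\beta_q=\beta_{q'}=n-2k\quad\mbox{and}\quad m_qm_{q'}|q-q'|^{2(n-2k)}<1.
\ee
Here $|q-q'|$ is the distance in $\R^{n+1}$, and
\[
m_q=2^{-n}c_nk\beta_q\max_{Z_q^-}|h_q|,\qquad c_n=\int_\R\sech^nt\,\ud t .
\]

We can now state the two main theorems.

\begin{thm}\label{thm:cpt}
Assume (K1), (K2), and that $\beta_q>\frac{n-2k}2$ for all $q\in\cC^-$. If every pair in $\cC^-$ is flat or steep, then there is a constant $C$ such that all $C^2$ solutions of \eqref{eq:main} satisfy
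\[
\|\ln v\|_{C^{4,\alpha}(\Sn)}\le C .
\]
\end{thm}

\begin{thm}\label{thm:deg}
Suppose in addition that every pair in $\cC^-$ is flat, which is the case if $\beta_q>n-2k$ on $\cC^-$. Then the total degree of the solutions of \eqref{eq:main} is
\be\label{eq:deg}
-1+(-1)^n\sum_{q\in\cC^-}d_q .
\ee
Consequently \eqref{eq:main} has a solution if $\sum_{\cC^-}d_q\ne(-1)^n$. This holds in particular if $K$ is invariant under a nontrivial finite group of isometries acting freely.
\end{thm}

The degree is that of Li \cite{Li89}; see Section \ref{sec:deg}. For Morse functions we obtain

\begin{cor}\label{cor:morse}
Let $\cK\in C^{2,\alpha}(\Sn)$ be a positive Morse function with $\Delta\cK\ne0$ at its critical points, and let $\cC^-$ be the set of critical points where $\Delta\cK<0$. Suppose that either $n=2k+1$, or $n=2k+2$ and
\[
\frac{\Delta\cK(q)\,\Delta\cK(q')}{\cK(q)\,\cK(q')}\,|q-q'|^4<\Big(\frac{2^n(n-2)}{c_n}\Big)^2
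\quad\mbox{for all distinct }q,q'\in\cC^-.
\]
Then the set of solutions of \eqref{eq:sk} is compact, and it is nonempty if
\[
\sum_{q\in\cC^-}(-1)^{\mathrm{ind}(\cK,q)}\ne(-1)^n.
\]
The set of solutions is also compact if $n=2k+3$.
\end{cor}

Our two thresholds agree with those found in \cite{LNW2}. It is shown there that, when both poles are local maxima of flatness order $\beta$, the degree of the axisymmetric solutions changes as $\beta$ crosses $n-2k$, and solutions of unbounded energy can occur for $\beta<\frac{n-2k}2$. We do not compute the degree when there is a steep pair. Among the borderline pairs, we treat only those in \eqref{eq:border}.

Our approach comes from the work of Han--Xiong--Zhang \cite{HXZ} on isolated singularities of the Yamabe equation, which develops the auxiliary functions of Chen--Lin \cite{CL97}. In that work a bubble is corrected by solutions of the linearized equation. On the large region beyond the bubble, which contains an uncontrolled singular point, only one-sided information is needed. This gives the critical upper bound, after which the necks are studied through a differential inequality for a spherical average.

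This scheme suits \eqref{eq:main} for the following reason. Since $f\le\sigma_1/n$, a solution of \eqref{eq:main} is a supersolution of the scalar curvature equation, and the defect is quadratically small on a bubble. Thus the whole region where \eqref{eq:main} degenerates can be treated as the singular point is treated in \cite{HXZ}. We carry out the one-sided comparison by testing against the kernel of the linearized operator. For the Yamabe equation, an adjoint identity was recently used in place of moving spheres by Han--Jiang--Wang--Xiong--Zhang \cite{HJWXZ}.

Two further points are needed. First, the spherical average has to be followed through the radius at which the equation ceases to be nearly linear. This is the source of the number $n-2k$. Second, the Pohozaev identity is replaced by an auxiliary function made of two pieces, one for each side of that radius. Convexity and superposition properties of the kind that we use appear in Li--Nguyen \cite{LN1,LN2}. The computation of the degree follows the deformation to constants in \cite{CGY,Li95,LNW1}.

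\medskip

In Section \ref{sec:red} we reduce Theorem \ref{thm:cpt} to a lower and an upper bound on the scales of the bubbles. Section \ref{sec:blow} contains the analysis of one bubble and the critical upper bound for solutions. The two bounds on the scales are proved in Sections \ref{sec:low} and \ref{sec:up}, and the degree is computed in Section \ref{sec:deg}. The ODE estimates used in Section \ref{sec:low} are deferred to Section \ref{sec:ode}.

\section{Reduction to two bounds on the scales and proof of compactness}\label{sec:red}

Set
\[
\nu=\frac{\mu-1}{2},\qquad \gamma=\frac{n-2k}{2},\qquad\mbox{so that}\quad \gamma=k\nu,\quad 2\nu+2=\frac nk .
\]
We regard $\Gamma$ also as a convex cone of symmetric matrices, on which $f$ is concave, increasing and superadditive. By symmetry, homogeneity and concavity,
\be\label{eq:trace}
f(B)\le\frac{\mathrm{tr}B}n\quad\mbox{in }\Gamma,\qquad f(I+B)=1+\frac{\mathrm{tr}B}n+O(|B|^2)\quad\mbox{as }B\to0 .
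\ee
Solutions are always understood to satisfy $\lambda(A_g)\in\Gamma$. We use two known results.

\medskip
\noindent\emph{Local estimates} (Guan--Wang \cite{GW}, Chen \cite{Ch}, Li \cite{Li09}). If $F(u^2|\ud x|^2)=K$ in $B_2\subset\R^n$, with $0<u\le A$ and $\|\ln K\|_{C^2}\le A$, then $|\nabla\ln u|+|\nabla^2\ln u|\le C(f,\Gamma,A)$ in $B_1$.

\medskip
\noindent\emph{Liouville theorem} (Li--Li \cite{LL}). If $F(u^2|\ud x|^2)=1$ in $\R^n$, then $u=2\va/(\va^2+|x-x_0|^2)$ for some $\va>0$ and $x_0\in\R^n$.

\medskip
Where $u$ is also bounded below, the equation is uniformly elliptic, and the Evans--Krylov and Schauder estimates apply.

With the degree in mind, we consider the equations $F(g)=K^s$, $0<s\le1$. From now on we assume (K1), (K2), and that $\beta_q>\gamma$ on $\cC^-$.

\begin{thm}\label{thm:unif}
Under the hypotheses of Theorem \ref{thm:deg}, the estimate of Theorem \ref{thm:cpt} holds for the solutions of $F(v^2g_0)=K^s$, uniformly in $s\in(0,1]$.
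\end{thm}

Both estimates rest on the following description of blow up.

\begin{prop}\label{prop:main}
Let $g_i=v_i^2g_0$ solve $F(g_i)=K_i:=K^{s_i}$, where $0<s_i\le1$, and let $\max v_i\to\infty$. Along a subsequence there are a nonempty set $\Sigma\subset\cC^-$ and positive numbers $\va_{i,q}\to0$, $q\in\Sigma$, such that $\delta_{i,q}:=s_i\va_{i,q}^{\beta_q}$ has the following properties.
\begin{itemize}
\item[(i)] For distinct $q,q'\in\Sigma$,
\be\label{eq:low}
(\va_{i,q}\va_{i,q'})^\gamma\le C\delta_{i,q}.
\ee
If $f=f_k$, then more precisely
\be\label{eq:sharp}
\Big(\frac{K_i(q)}{K_i(q')}\Big)^{\gamma/2}\Big(\frac{\va_{i,q}\va_{i,q'}}{|q-q'|^2}\Big)^{\gamma}\le(m_q+o(1))\,\delta_{i,q}.
\ee
\item[(ii)] The set $\Sigma$ has at least two points. For every $q\in\Sigma$ and $\eta\in(0,\gamma)$,
\be\label{eq:up}
\delta_{i,q}\le\Big(\va_{i,q}\max_{q'\in\Sigma\setminus\{q\}}\va_{i,q'}\Big)^{\gamma-\eta}\quad\mbox{for large }i.
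\ee
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:cpt} and \ref{thm:unif}]
At a maximum point of $v$ we have $A_g\ge A_{g_0}$, so $v^{-2}\le K^s$ there. Hence an upper bound for $v$ gives a $C^2$ bound for $\ln v$ by the local estimates, and then a $C^{4,\alpha}$ bound. It remains to rule out a sequence as in Proposition \ref{prop:main}.

We claim that $\Sigma$ contains no flat pair. Let $q\ne q'$ be in $\Sigma$, and write $\va,\va'$ and $\beta,\beta'$ for their scales and orders. Raise \eqref{eq:low} to the power $1/\beta$, exchange the two points, and multiply the results. This gives
\[
(\va\va')^{\gamma(1/\beta+1/\beta')}\le C\va\va',
\]
so $1/\beta+1/\beta'\ge1/\gamma$. If $f=f_k$ and $\beta=\beta'=2\gamma$, the product of the two inequalities \eqref{eq:sharp} gives $m_qm_{q'}|q-q'|^{4\gamma}\ge1$. The claim follows. As $\Sigma$ has at least two points, Theorem \ref{thm:unif} is proved.

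For Theorem \ref{thm:cpt} we have $s_i=1$. Along a subsequence, let $q,q'$ be the points of $\Sigma$ with the two largest scales. By \eqref{eq:up}, both $\va^\beta$ and $\va'^{\beta'}$ are at most $(\va\va')^{\gamma-\eta}$. Thus
\[
\va\va'\le(\va\va')^{(\gamma-\eta)(1/\beta+1/\beta')}.
\]
Since $\eta$ is arbitrary, $1/\beta+1/\beta'\le1/\gamma$. So this pair is neither flat nor steep, a contradiction.
\end{proof}

\section{Blow up analysis near a single bubble}\label{sec:blow}

Let $g_i$ be as in Proposition \ref{prop:main}. We pass to subsequences freely.

By a \emph{chart at $q$} we mean a conformal diffeomorphism $x:\Sn\setminus\{q^*\}\to T_q\Sn=\R^n$, for some $q^*\ne q$, with $x(q)=0$ and $\ud x_q=\mathrm{id}$. In a chart, $\varphi$ has bounded first and second derivatives on $\R^n$. A chart agrees with normal coordinates to first order. So if $q\in\cC$, then (K1) holds in it with the same $Q_q$, and $|\nabla\varphi(x)|\le C|x|^{\beta_q-1}$ on $\R^n$.

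Given $x_i\to0$ and $\va_i\to0$, put $y=(x-x_i)/\va_i$. We equip $\R^n\cup\{\infty\}$ with the round metric $g_*=4(1+|y|^2)^{-2}|\ud y|^2$ and write
\[
\hat g_i:=K_i(x_i)\,g_i=(1+\zeta_i)^{\frac4{n-2}}g_*,\qquad F(\hat g_i)=\kappa_i(y):=\frac{K_i(x_i+\va_iy)}{K_i(x_i)} .
\]
We call $(x_i,\va_i)$ a \emph{bubble at $q$} if
\[
\zeta_i(0)=0,\qquad\nabla\zeta_i(0)=0,\qquad \zeta_i\to0\quad\mbox{in }C^2_{loc}(\R^n).
\]
Bubbles arise in the usual way. Suppose that
\be\label{eq:select}
p_i\to q,\quad v_i(p_i)\to\infty,\quad v_i\le2v_i(p_i)\ \mbox{ in }B_{R_i/v_i(p_i)}(p_i),\quad R_i\to\infty .
\ee
Write $g_i=u_i^2|\ud x|^2$ in any chart at $q$. By the two results quoted in Section \ref{sec:red}, the rescalings of $u_i$ at $p_i$ converge in $C^2_{loc}$ to a standard solution. That solution has a nondegenerate maximum. Let $x_i$ be the corresponding critical point of $u_i$, and let $\va_i=2K_i(x_i)^{-1/2}/u_i(x_i)$. Then $(x_i,\va_i)$ is a bubble, $\va_i$ is comparable to $1/v_i(p_i)$, and $|x_i-x(p_i)|\le C\va_i$.

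The kernel of $\Delta_{g_*}+n$ is spanned by
\[
Y_j=\frac{2y_j}{1+|y|^2}\quad(j\le n),\qquad Y_{n+1}=\frac{|y|^2-1}{|y|^2+1}.
\]
If $|\nabla P|\le C(1+|y|)^{\beta-1}$ with $2\le\beta<n$, integration by parts gives
\be\label{eq:parts}
n\int PY_j\,\ud\omega=\int\pa_jP\,\ud\omega\quad(j\le n),\qquad n\int PY_{n+1}\,\ud\omega=\int y\cdot\nabla P\,\ud\omega .
\ee
For $q\in\cC$ and $\va\ge0$ let $H_q(x,\va)=\int Q_q(x+\va y)\,\ud\omega(y)$. This function is $C^1$ and homogeneous of degree $\beta_q$, and
\be\label{eq:H}
\nabla_xH_q(x,0)=\nabla Q_q(x),\qquad \nabla H_q(\xi,1)=\big(\nabla h_q,\ \beta_qh_q-\xi\cdot\nabla h_q\big)(\xi).
\ee
By (K1) and (K2), $\nabla H_q$ vanishes only at the origin.

The next lemma assumes nothing about $g_i$ outside the bubble.

\begin{lem}\label{lem:one}
If $(x_i,\va_i)$ is a bubble at $q$, then $q\in\cC^-$ and, along a subsequence, $x_i/\va_i\to\xi\in Z_q^-$. Put $\beta=\beta_q$, $\delta_i=s_i\va_i^\beta$ and $P(y)=Q_q(\xi+y)-Q_q(\xi)$. Then
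\be\label{eq:kappa}
|\kappa_i-1|\le C\min\{1,\delta_i(1+|y|)^\beta\},\qquad(\kappa_i-1)/\delta_i\to P\quad\mbox{pointwise}.
\ee
Moreover $\zeta_i/\delta_i$ is bounded in $W^{2,2n}_{loc}(\R^n)$. Along a subsequence it converges in $C^1_{loc}(\R^n)$ to a function $\zeta\in L^1(\Sn,g_*)$ with
\be\label{eq:limit}
-(\Delta_{g_*}+n)\zeta=\tfrac{n(n-2)}4\,(P+M\,\mathrm{Dirac}_\infty),\qquad M>0 .
\ee
\end{lem}

\begin{proof}
\emph{Step 1.} We first obtain \eqref{eq:kappa} with provisional choices of $\beta$, $\delta_i$ and $P$.

If $q\notin\cC$, take $\beta=2$ and $\delta_i=s_i(\va_i|\nabla\varphi(x_i)|+\va_i^2)$. By Taylor's formula, \eqref{eq:kappa} holds with
\[
P(y)=e\cdot y+\tfrac t2\nabla^2\varphi(0)(y,y),\qquad t\ge0,\quad|e|+t=1,
\]
where $t=0$ unless $q$ is a critical point of $K$.

If $q\in\cC$, take $\beta=\beta_q$ and $\delta_i=s_i\va_i(|x_i|+\va_i)^{\beta-1}$. Let $(\bar x,\bar\va)$ be the limit of $(x_i,\va_i)/(|x_i|+\va_i)$. Integrating $\nabla\varphi$ along segments and using (K1), we get \eqref{eq:kappa} with $P(0)=0$ and $\nabla P(y)=\nabla Q_q(\bar x+\bar\va y)$.

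In both cases $\beta<n$, so $(\kappa_i-1)/\delta_i\to P$ in $L^1(\Sn,g_*)$.

\emph{Step 2.} Let $p=\frac{n+2}{n-2}$, $c=\frac{n(n-2)}4$ and $S_i=R_{\hat g_i}/(n(n-1))$. The scalar curvature equation $-\Delta_{g_*}\zeta_i+c(1+\zeta_i)=cS_i(1+\zeta_i)^p$ can be written as
\be\label{eq:lin}
-c^{-1}(\Delta_{g_*}+n)\zeta_i=E_i+(\kappa_i-1)(1+p\zeta_i)\quad\mbox{on }\Sn,
\ee
where
\[
E_i=(S_i-\kappa_i)(1+\zeta_i)^p+\kappa_i\big[(1+\zeta_i)^p-1-p\zeta_i\big].
\]
By \eqref{eq:trace} we have $S_i\ge\kappa_i$. Together with the convexity of the $p$-th power, this shows that $E_i\ge0$ on the whole sphere. Fix $1<r<\frac n{n-2}$ and set
\[
N_i=\delta_i+\|E_i\|_{L^1(\Sn)}+\|\zeta_i\|_{L^r(\Sn)} .
\]

On any fixed ball $B_R\subset\R^n$, the identity $F(\hat g_i)-F(g_*)=\kappa_i-1$ is a linear equation for $\zeta_i$. Its coefficients converge uniformly to those of $-c^{-1}(\Delta_{g_*}+n)$. The interior $L^p$ estimates give
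\be\label{eq:W2}
\|\zeta_i\|_{W^{2,2n}(B_R)}\le C_RN_i .
\ee
By the second part of \eqref{eq:trace}, $E_i\le C_R(|\zeta_i|+|\nabla\zeta_i|+|\nabla^2\zeta_i|)^2$ in $B_R$. Since $\zeta_i\to0$ in $C^2(B_R)$, it follows that $\int_{B_R}E_i=o(N_i)$. Hence $E_i/N_i\rightharpoonup M\,\mathrm{Dirac}_\infty$ as measures, for some $M\ge0$.

The functions $\kappa_i$ are uniformly bounded and tend to $1$ pointwise. So $\|(\kappa_i-1)\zeta_i\|_{L^1}=o(N_i)$ by H\"older's inequality. By \eqref{eq:lin}, $\Delta_{g_*}\zeta_i/N_i$ is bounded in $L^1$. Therefore $\zeta_i/N_i\to\zeta$ strongly in $L^r(\Sn)$, and also in $C^1_{loc}(\R^n)$ by \eqref{eq:W2}. With $\bar\delta=\lim\delta_i/N_i$ we obtain
\[
-c^{-1}(\Delta_{g_*}+n)\zeta=\bar\delta P+M\,\mathrm{Dirac}_\infty,\qquad \bar\delta+M+\|\zeta\|_{L^r}=1,
\]
together with $\zeta(0)=0$ and $\nabla\zeta(0)=0$. Testing with the $Y_j$ and using \eqref{eq:parts} gives
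\be\label{eq:balance}
\bar\delta\int\nabla P\,\ud\omega=0,\qquad \bar\delta\int y\cdot\nabla P\,\ud\omega=-\frac{nM}{|\Sn|}\le0 .
\ee
If $\bar\delta=0$, then $M=0$, and $\zeta$ is a combination of the $Y_j$ which vanishes at $0$ with its gradient. Then $\zeta=0$, which is impossible. So $\bar\delta>0$.

\emph{Step 3.} If $q\notin\cC$, the first part of \eqref{eq:balance} gives $e=0$. Then $q$ is a critical point, and the second part gives $\Delta K(q)\le0$. This is a contradiction, so $q\in\cC$.

Now \eqref{eq:balance} says that $\nabla_xH_q(\bar x,\bar\va)=0$ and $\pa_\va H_q(\bar x,\bar\va)\le0$. By \eqref{eq:H}, (K1) and (K2), we conclude that $\bar\va>0$, that $\xi=\bar x/\bar\va\in Z_q^-$, and that $M>0$. Finally, the ratios of $s_i\va_i^\beta$, the provisional $\delta_i$ and $N_i$ have positive limits. The lemma follows after renormalization.
\end{proof}

\begin{prop}\label{prop:crit}
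Let $d_-=\min\{1,\dist(\cdot,\cC^-)\}$. Then
\be\label{eq:crit}
v_i+|\nabla\ln v_i|\le C/d_-\quad\mbox{on }\Sn .
\ee
\end{prop}

\begin{proof}
Let $p_i$ be a maximum point of $d_-v_i$, and suppose that $d_-(p_i)v_i(p_i)\to\infty$. Since $v_i\le2v_i(p_i)$ within distance $d_-(p_i)/2$ of $p_i$, condition \eqref{eq:select} holds. Lemma \ref{lem:one} then gives $d_-(p_i)\le C/v_i(p_i)$, a contradiction. The gradient bound follows from the local estimates by scaling.
\end{proof}

Fix small disjoint closed balls $B_q$ centered at the points $q\in\cC^-$. We may assume that each sequence $\max_{B_q}v_i$ is either bounded or tends to infinity. Let $\Sigma$ be the set of points of the second kind. It is nonempty by \eqref{eq:crit}. For $q\in\Sigma$ define
\[
\va_{i,q}=2K_i(q)^{-1/2}\big/\max_{B_q}v_i .
\]
The maximum points of $v_i$ in $B_q$ satisfy \eqref{eq:select}. So in any chart at $q$ there is a bubble $(x_i,\va_i)$ with $\va_i=(1+o(1))\va_{i,q}$. Factors $1+o(1)$ do not affect Proposition \ref{prop:main}, and we shall not distinguish between $\va_i$ and $\va_{i,q}$.

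\section{The lower bound in Proposition \ref{prop:main}}\label{sec:low}

Fix $q\in\Sigma$ and a chart at $q$, and keep the notation of Lemma \ref{lem:one}. Write $\hat g_i=w_i^{-2}|\ud y|^2$, and let $\bar w_i(r)$ be the average of $w_i$ over $\{|y|=r\}$. Set
\[
\rho_i(t)=\frac{e^t}{\bar w_i(e^t)},\qquad\theta_i=\frac{\rho_i'}{\rho_i}.
\]
The next lemma is proved in Section \ref{sec:ode}, using only Lemma \ref{lem:one}.

\begin{lem}\label{lem:ode}
For large $i$,
\be\label{eq:odeA}
\rho_i(t)\le C\big(e^{-t}+\delta_i^{1/\gamma}e^t\big)\quad\mbox{for all }t\ge0 .
\ee
There is a constant $C_*$ such that, for any sequence $t_i^*\ge1$ with $\theta_i(t_i^*)>0$,
\be\label{eq:odeB}
\limsup_{i\to\infty}\ \delta_i^{-1}\big(1+\theta_i(t_i^*)\big)^k\big(\rho_i(t_i^*)e^{-t_i^*}\big)^\gamma\le2^{n/2}C_* .
\ee
If $f=f_k$, one can take $C_*=m_q$.
\end{lem}

We first deduce a pointwise estimate, needed in the next section:
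\be\label{eq:point}
v_i(p)\le C\sum_{q\in\Sigma}\frac{\va_{i,q}}{\va_{i,q}^2+|p-q|^2}+o(1)\quad\mbox{uniformly in }p\in\Sn .
\ee
Indeed, for a small fixed $r_1$ and $\va_i\le r\le r_1$, estimate \eqref{eq:odeA} gives
\[
\min_{|x-x_i|=r}v_i\le C\Big(\frac{\va_i}{r^2}+\frac{\delta_i^{1/\gamma}}{\va_i}\Big).
\]
The last term tends to zero because $\beta_q>\gamma$. Since $|x_i|\le C\va_i$, the gradient bound in \eqref{eq:crit} lets us replace the minimum by the maximum when $r\ge C'\va_i$. For smaller $r$ we use $v_i\le C/\va_i$. This proves \eqref{eq:point} near $\Sigma$. Away from $\Sigma$, the functions $v_i$ are bounded, hence so are $|\nabla\ln v_i|$, and therefore $v_i\to0$ there.

\begin{proof}[Proof of Proposition \ref{prop:main} (i)]
Let $D=|q-q'|$ and $\va_i'=\va_{i,q'}$. Use the chart at $q$ which sends $q'$ to infinity. It satisfies $|x(p)|=D|p-q|/|p-q'|$. Hence $x'=D^2x/|x|^2$ is, up to an isometry, a chart at $q'$. Put
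\[
\tilde y=\frac{D^2}{\va_i\va_i'}\,\frac y{|y|^2}=\frac{D^2}{\va_i'}\,\frac{x-x_i}{|x-x_i|^2}.
\]
The M\"obius map from $\tilde y$ to $x'/\va_i'$ tends to the identity. Let $\ell=\lim(K_i(q)/K_i(q'))^{1/2}$. By Lemma \ref{lem:one} at $q'$, there is $\xi'\in\R^n$ such that
\[
\hat g_i\to\frac{4\ell^2|\ud\tilde y|^2}{(1+|\tilde y-\xi'|^2)^2}\quad\mbox{in }C^2_{loc}.
\]
The quantity $w_i/|y|$, whose average is $1/\rho_i$, is unchanged by the passage from $y$ to $\tilde y$. Fix a large $R$. The sphere $|\tilde y|=R$ corresponds to $e^{-t_i^*}=R\va_i\va_i'/D^2$, and
\[
\rho_i(t_i^*)\to\frac{2\ell R}{R^2+1+|\xi'|^2},\qquad\theta_i(t_i^*)\to\frac{R^2-1-|\xi'|^2}{R^2+1+|\xi'|^2}>0 .
\]
We insert this in \eqref{eq:odeB} and let $R\to\infty$. Since $k+\gamma=n/2$, the result is
\[
\limsup_{i\to\infty}\delta_i^{-1}\big(\ell\va_i\va_i'/D^2\big)^\gamma\le C_* .
\]
This proves \eqref{eq:low} and \eqref{eq:sharp}.
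\end{proof}

\section{Details in proving the upper bound in Proposition \ref{prop:main}}\label{sec:up}

For a metric $g=V^{2/\nu}|\ud X|^2$, a direct computation gives
\[
2VA_g=\cA[V]:=-\frac2\nu\nabla^2V-\frac{\Pi(\nabla V)}{\nu^2V},\qquad \Pi(p)=|p|^2I-(\mu+1)\,p\otimes p .
\]
Thus $F(g)=\kappa$ reads $f(\cA[V])=\kappa V^{1+2/\nu}$. By the definition of $\mu$, we have $\Pi(p)\in\overline\Gamma$ for all $p\in\R^n$. If $V=\sum_jV_j$ with $V_j>0$, then, since $\Pi$ is quadratic,
\be\label{eq:super}
\cA[V]-\sum_j\cA[V_j]=\frac1{\nu^2}\sum_jV_j\,\Pi\Big(\frac{\nabla V_j}{V_j}-\frac{\nabla V}V\Big)\in\overline\Gamma .
\ee
Also, because $\mu>1$,
\be\label{eq:power}
\cA[|X|^{-a}]=\frac{a(2\nu-a)}{\nu^2}\,|X|^{-a-2}\Big(I-2\frac{X\otimes X}{|X|^2}\Big)\in\Gamma\quad\mbox{for }0<a<2\nu .
\ee

\begin{proof}[Proof of Proposition \ref{prop:main} (ii)]
Fix $q\in\Sigma$ and a chart at $q$, with the notation of Lemma \ref{lem:one}. Let $q_1,\dots,q_N$ be the other points of $\Sigma$. Put $e_i=\va_i\max_j\va_{i,q_j}$, with $e_i=0$ if $N=0$. Both assertions follow once we derive a contradiction from the assumption that
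\be\label{eq:contra}
\delta_i>e_i^{\gamma-\eta}\quad\mbox{along a subsequence.}
\ee
We shall show that \eqref{eq:contra} leaves no room for the Dirac mass in \eqref{eq:limit}.

\emph{Step 1: inversion.} Let $X=y/|y|^2$. Write $\hat g_i=V_i^{2/\nu}|\ud X|^2$, so that
\[
V_i=V_*(1+\zeta_i)^{\frac{2\nu}{n-2}},\qquad V_*=\Big(\frac2{1+|X|^2}\Big)^\nu,\qquad\cA[V_*]=V_*^{1+2/\nu}I .
\]
Let $X_0=0$, and let $X_1,\dots,X_N$ be the images of $q_1,\dots,q_N$. Then $|X_j|\le C\va_i$. Put $d=d(X)=\min_{0\le j\le N}|X-X_j|\le|X|$. For $|X|\le1$ we have
\begin{gather}
|\kappa_i-1|\le C\min\{1,\delta_id^{-\beta}\},\label{eq:kX}\\
d\,V_i^{1/\nu}\le C|X|+C\min\{1,e_i/d\}+o(1).\label{eq:VX}
\end{gather}
The first estimate follows from \eqref{eq:kappa}. For the second, note that the M\"obius map $X\mapsto p\in\Sn$ has conformal factor $J\simeq\va_i/(\va_i^2+|X|^2)$, where $\simeq$ means equality up to bounded factors. Moreover
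\[
V_i^{1/\nu}\simeq Jv_i,\qquad \va_i^2+|p-q|^2\simeq\va_iJ,\qquad|p-q_j|^2\simeq J|X-X_j|^2/\va_i .
\]
Hence \eqref{eq:point} becomes
\[
V_i^{1/\nu}\le C+C\sum_{j=1}^N\frac{\va_i\va_{i,q_j}}{(\va_i\va_{i,q_j})^2+|X-X_j|^2}+\frac{o(1)}{|X|},
\]
which implies \eqref{eq:VX}. In particular $V_i\le Cd^{-\nu}$.

\emph{Step 2: the auxiliary function.} Choose $a$ and $b$ with
\be\label{eq:ab}
\nu<a<2\nu,\qquad\max\{a,\beta-2\}<b<n-2,\qquad\frac{(a-\nu)(b+2)}{a+2}>\gamma-\eta .
\ee
This is possible because the last quotient tends to $k\nu=\gamma$ as $(a,b)\to(2\nu,n-2)$. With small constants $c_0$ and $r_0$ to be fixed, define for $0<\tau\le r_0$
\[
\Psi^{(c)}_\tau=c_0\tau^2\sum_{j=0}^N\Big(\frac\tau{|X-X_j|}\Big)^c\quad(c=a,b),\qquad\Psi_\tau=\min\{\Psi^{(a)}_\tau,\Psi_\tau^{(b)}\}.
\]
Then
\be\label{eq:Psilow}
\Psi_\tau/d^2\ge c_0\min\{(\tau/d)^{a+2},(\tau/d)^{b+2}\}.
\ee
We claim that there is $c_1>0$ such that, for all small $c_0$ and $r_0$, the following holds. If $|X|\le r_0$, $d>0$, and $c\in\{a,b\}$ attains the minimum at $X$, then at this point
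\be\label{eq:barrier}
\cA[V_*+\Psi^{(c)}_\tau]\in\Gamma,\qquad f\big(\cA[V_*+\Psi^{(c)}_\tau]\big)\ge V_*^{1+2/\nu}+c_1\Psi_\tau/d^2 .
\ee

For $c=a$ this follows from \eqref{eq:super}, \eqref{eq:power} and the superadditivity of $f$.

Let $c=b$, and write $\Psi=\Psi_\tau^{(b)}$. Then $(\tau/d)^b\le(N+1)(\tau/d)^a$. So $\tau\le Cd$ and $\Psi/d^2\le Cc_0$. Also $d|\nabla\Psi|+d^2|\nabla^2\Psi|\le C\Psi$. Thus $\cA[V_*+\Psi]$ is close to $V_*^{1+2/\nu}I$, and \eqref{eq:trace} gives
\[
f(\cA[V_*+\Psi])\ge V_*^{1+2/\nu}-\frac2{n\nu}\Delta\Psi-C(r_0+c_0)\frac\Psi{d^2}.
\]
Since $0<b<n-2$, we have $-\Delta\Psi\ge\Psi/(Cd^2)$. This proves \eqref{eq:barrier}. We now fix $c_0$.

\emph{Step 3: comparison.} Let $\tau_i=(L\delta_i)^{1/(b+2)}$. We claim that, for $r_0$ small, then $L\ge1$ large, and then $i$ large,
\be\label{eq:slide}
V_i<V_*+\Psi_\tau\quad\mbox{in }\overline B_{r_0}\quad\mbox{for all }\tau\in[\tau_i,r_0].
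\ee

On $\pa B_{r_0}$ we have $V_i-V_*\le C(r_0)\delta_i$ by Lemma \ref{lem:one}, while $\Psi_\tau\ge c_0L\delta_ir_0^{-b}$. So \eqref{eq:slide} holds there if $L$ is large. It also holds for $\tau=r_0$. Indeed, on a small fixed ball about $0$ this follows from $V_i\le Cd^{-\nu}$ and $a>\nu$, and outside that ball $V_i\to V_*$ uniformly.

Suppose that \eqref{eq:slide} fails, and let $\tau$ be the largest value for which it does. As $V_i$ is bounded for each $i$, it touches $V_*+\Psi_\tau$ from below at an interior point where $d>0$. There it also touches $V_*+\Psi_\tau^{(c)}$ from below, for the minimizing $c$. Hence $\cA[V_i]\ge\cA[V_*+\Psi_\tau^{(c)}]$ at that point. By \eqref{eq:barrier} and the equation,
\be\label{eq:touch}
c_1\frac{\Psi_\tau}{d^2}\le\kappa_iV_i^{1+2/\nu}-V_*^{1+2/\nu}\le C|\kappa_i-1|+C\big(dV_i^{1/\nu}\big)^2\,\frac{\Psi_\tau}{d^2}.
\ee

We estimate the two terms on the right. Since $\delta_i\le\tau^{b+2}$ and $\min\{1,t\}\le t^{2/\beta}$, estimate \eqref{eq:kX} gives
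\[
|\kappa_i-1|\le\begin{cases}Cr_0^{\,b+2-\beta}(\tau/d)^{b+2}&\mbox{if }d\ge\tau,\\[1mm]
Cr_0^{\,2(b+2-\beta)/\beta}(\tau/d)^2&\mbox{if }d\le\tau .\end{cases}
\]
By \eqref{eq:Psilow}, the first term is at most $\frac{c_1}3\Psi_\tau/d^2$ when $r_0$ is small.

Next, at the touching point $d^{a-\nu}\ge\tau^{a+2}/C$. This is clear if $d\ge\tau$. If $d\le\tau$, it follows from \eqref{eq:Psilow} and $\Psi_\tau\le V_i\le Cd^{-\nu}$. Since $\tau^{b+2}\ge\delta_i>e_i^{\gamma-\eta}$, the last condition in \eqref{eq:ab} shows that $e_i/d\to0$. So \eqref{eq:VX} gives $dV_i^{1/\nu}\le Cr_0+o(1)$. The second term is therefore also at most $\frac{c_1}3\Psi_\tau/d^2$. This contradicts \eqref{eq:touch}, and \eqref{eq:slide} is proved.

\emph{Step 4.} Take $\tau=\tau_i$ in \eqref{eq:slide}. Then $V_i-V_*\le c_0L\delta_i\sum_j|X-X_j|^{-b}$. Dividing by $\delta_i$ and passing to the limit, we find
\[
\zeta\le C|X|^{-b}\quad\mbox{for }0<|X|\le r_0 .
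\]
On the other hand, $P$ and $\zeta$ are integrable and $M>0$. So \eqref{eq:limit} shows that the average of $\zeta$ over $\{|X|=r\}$ is asymptotic to a positive multiple of $r^{2-n}$ as $r\to0$. Since $b<n-2$, this is a contradiction.
\end{proof}

\section{The degree and existence of solutions}\label{sec:deg}

We use the unknown $\psi=\ln v$ and write $F[\psi]=F(e^{2\psi}g_0)$. Let $\cO_C$ be the set of $\psi$ with $\|\psi\|_{C^{4,\alpha}}<C$ for which $\lambda(A_{e^{2\psi}g_0})$ lies in $\Gamma$, at distance more than $1/C$ from $\pa\Gamma$. The total degree is $\deg(F-K,\cO_C,0)$ for large $C$, in the sense of \cite{Li89}; see also \cite{LNW1}.

This degree is additive and homotopy invariant, and it vanishes if there is no solution. A solution with invertible linearization $-a^{jl}\nabla_{jl}+\cdots$ contributes $(-1)^m$, where $m$ is the number of negative eigenvalues counted with algebraic multiplicity.

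By the Liouville theorem, the solutions of $F[\psi]=1$ are
\[
\psi_z(p)=\ln\frac{1-|z|^2}{|p-z|^2},\qquad z\in B^{n+1}=\{z\in\R^{n+1}:|z|<1\}.
\]
Define
\[
\Phi(z)=\frac1{|\Sn|}\int_{\Sn}\varphi\,e^{n\psi_z}.
\]

\begin{lem}\label{lem:Phi}
The critical set of $\Phi$ is a compact subset of $B^{n+1}$, and $(-1)^n\deg(\nabla\Phi)$ equals \eqref{eq:deg}.
\end{lem}

\begin{proof}
A chart at $q$ extends to a M\"obius map from $B^{n+1}$ onto the half space $\{(x,\va):\va>0\}$. In these coordinates
\[
\Phi(x,\va)=\int\varphi(x+\va y)\,\ud\omega(y).
\]
So $\Phi$ is $C^1$ on the closed ball, with boundary values $\varphi$. By dominated convergence, as $(x,\va)\to0$,
\begin{align*}
\pa_\va\Phi&=\Big(\frac{\Delta\varphi(q)}{n-2}+o(1)\Big)\va>0&&\mbox{if }\nabla K(q)=0\mbox{ and }q\notin\cC,\\
\nabla\Phi&=\nabla H_q+o\big((|x|+\va)^{\beta_q-1}\big)&&\mbox{if }q\in\cC .
\end{align*}
Hence $\Phi$ has no interior critical point near $\Sn$.

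Choose a collar $\Sn\times[0,\va_0)$ which agrees with the coordinates $(x,\va)$ near each $q\in\cC$. Take gradients in a metric that is a product on the collar. For small $\va$, the tangential gradient of $\Phi$ on $\Sn\times\{\va\}$ vanishes only near critical points of $K$.

Near the critical points outside $\cC$, the field $\nabla\Phi$ points inward at these zeros. Near $q\in\cC$, by \eqref{eq:H}, the zeros are of the form $x=\va\xi$ with $\xi$ close to a critical point of $h_q$. At such a zero $\nabla\Phi$ points outward exactly when $h_q(\xi)<0$. So the zeros at which $\nabla\Phi$ points outward have total tangential index $\sum_{\cC^-}d_q$.

By Morse's formula \cite{M}, the degree of a vector field on a ball, plus the total index of its tangential part on the portion of the boundary where it points inward, equals $1$. For $-\nabla\Phi$ this reads
\[
(-1)^{n+1}\deg(\nabla\Phi)+(-1)^n\sum_{\cC^-}d_q=1 .\qedhere
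\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deg}]
Let $D\Subset B^{n+1}$ be an open ball containing the critical set of $\Phi$. By Theorem \ref{thm:unif}, we can fix $C$ so that $\cO_C$ contains all solutions of $F[\psi]=e^{s\varphi}$, $0<s\le1$, and all $\psi_z$ with $z\in\overline D$. The degree is then independent of $s$, and we compute it for small $s$. Let $D'\Subset B^{n+1}$ be an open ball containing all $z$ with $\psi_z\in\overline{\cO_C}$.

The linearization of $F$ at $\psi_z$ is $-\frac2n(\Delta_{g_z}+n)$, where $g_z=e^{2\psi_z}g_0$. It has one negative eigenvalue, and its kernel has the basis $\chi_j=\pa_{z_j}\psi_z$, $1\le j\le n+1$. We write $\langle\cdot,\cdot\rangle$ for the product of $L^2(g_z)$. For $z\in\overline{D'}$ and small $s$, the implicit function theorem gives a unique small pair $\phi(z,s)\perp\mathrm{span}\{\chi_j\}$ and $c(z,s)\in\R^{n+1}$ such that
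\be\label{eq:LS}
F[\psi_z+\phi]-e^{s\varphi}=\sum_jc_j\chi_j .
\ee
Both are smooth in $(z,s)$ and vanish at $s=0$. Pairing with $\chi_l$ gives, in $C^1(\overline{D'})$,
\be\label{eq:c}
\sum_jc_j\langle\chi_j,\chi_l\rangle=-s\langle\varphi,\chi_l\rangle+O(s^2)=-\frac{s|\Sn|}n\,\pa_l\Phi+O(s^2).
\ee
As $s\to0$, the solutions in $\overline{\cO_C}$ approach the family $\{\psi_z\}$, by compactness and the Schauder estimates. So for small $s$ each of them has the form $\psi_z+\phi(z,s)$ with $z\in D'$ and $c(z,s)=0$.

The $\chi_j$ are linearly independent at each $z$. So by Sard's theorem there are smooth functions $\tilde\varphi$, arbitrarily close to $\varphi$ in $C^0$, whose extensions $\tilde\Phi$ are Morse functions on $\overline{D'}$. The reduction above holds uniformly along the segment from $\varphi$ to $\tilde\varphi$. Along this segment the critical points in $\overline{D'}$ stay in $D$, so for small $s$ no solution lies on $\pa\cO_C$. We may therefore assume that $\Phi$ is a Morse function. By \eqref{eq:c}, the solutions then correspond bijectively to its critical points.

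Let $\mathcal L$ be the linearization at such a solution. Differentiating \eqref{eq:LS} gives
\[
\mathcal L(\chi_l+\pa_{z_l}\phi)=\sum_j(\pa_{z_l}c_j)\chi_j .
\]
Apply the spectral projection of $\mathcal L$ associated with its $n+1$ eigenvalues near $0$. The projections of $(\chi_l+\pa_{z_l}\phi)$ and of $(\chi_l)$ are two nearby bases of its range. So the product of these eigenvalues has the sign of $\det(\pa_zc)$. By \eqref{eq:c}, that sign is $(-1)^{n+1}\mathrm{sgn}\det\nabla^2\Phi$. There is exactly one other negative eigenvalue. The solution thus contributes $(-1)^n\mathrm{sgn}\det\nabla^2\Phi$, and \eqref{eq:deg} follows from Lemma \ref{lem:Phi}.

Finally, suppose that $K$ is invariant under a freely acting group of order $N\ge2$. Then $\sum d_q$ is divisible by $N$, so \eqref{eq:deg} is not zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:morse}]
Here $\beta_q=2$ and $Q_q(x)=\nabla^2\cK(q)(x,x)/(2k\cK(q))$. For $q\in\cC^-$ we have $Z_q^-=\{0\}$ and $d_q=(-1)^{\mathrm{ind}(\cK,q)}$. Since $\int|y|^2\ud\omega=\frac n{n-2}$,
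\[
m_q=\frac{c_n|\Delta\cK(q)|}{2^n(n-2)\cK(q)} .
\]
The condition $\beta_q>\gamma$ holds for $n\le2k+3$. All pairs are flat if $n=2k+1$, and all are steep if $n=2k+3$. If $n=2k+2$, the assumed inequality is \eqref{eq:border}. Theorems \ref{thm:cpt} and \ref{thm:deg} now apply.
\end{proof}

\section{Details of the ODE estimates \eqref{eq:odeA} and \eqref{eq:odeB}}\label{sec:ode}

We drop the index $i$ from functions. Let $\bar g=\bar w^{-2}|\ud y|^2=\rho^2(\ud t^2+g_{\mathbb S^{n-1}})$, where $t=\ln|y|$. We first check that averaging produces a supersolution.

\begin{lem}\label{lem:avg}
We have $\lambda(A_{\bar g})\in\Gamma$ and $F(\bar g)\ge\min_{|y|=e^t}\kappa$. The functions
\[
W_-=\tfrac12(1-\theta)\rho^\nu e^{\nu t},\qquad W_+=\tfrac12(1+\theta)\rho^\nu e^{-\nu t}
\]
are positive, $W_-$ is increasing, and $W_+$ is decreasing. In particular $|\theta|<1$.
\end{lem}

\begin{proof}
For $g=w^{-2}|\ud y|^2$ we have $2wA_g=\mathcal B[w]:=2\nabla^2w-w^{-1}|\nabla w|^2I$. So the equation is $f(\mathcal B[w])=\kappa/w$. The function $\bar w$ is the average of the rotations of $w$. Since $|p|^2/w$ is convex in $(p,w)$, the matrix $\mathcal B[\bar w]$ is at least the corresponding average of the matrices $\mathcal B$. Hence it lies in $\Gamma$. By concavity and Jensen's inequality,
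\[
f(\mathcal B[\bar w])\ge\overline{\kappa/w}\ge(\min\kappa)/\bar w .
\]

The eigenvalues $2\lambda(A_{\bar g})$ are $(\Lambda_0,\Lambda,\dots,\Lambda)$, where
\be\label{eq:eig}
\Lambda=\frac{1-\theta^2}{\rho^2},\qquad\Lambda_0=-\frac{2\theta'}{\rho^2}-\Lambda .
\ee
We have $\Lambda_0+\mu\Lambda>0$. For $\Lambda>0$ this is the definition of $\mu$, and for $\Lambda\le0$ it follows from $\Gamma\subset\Gamma_1$. Equivalently, $\theta'<\nu(1-\theta^2)$. The monotonicity follows, because
\[
W_\mp'=\pm\tfrac12\rho^\nu e^{\pm\nu t}\big(\nu(1-\theta^2)-\theta'\big).
\]
The metric $\hat g$ is regular at $0$ and at $\infty$. So $W_-(-\infty)=0=W_+(+\infty)$, which gives the positivity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
Let $l=k$ if $f=f_k$, and $l=1$ otherwise. Put
\[
S=\frac{\sigma_l(\Lambda_0,\Lambda,\dots,\Lambda)}{\binom nl}=\Lambda^{l-1}\,\frac{(n-l)\Lambda+l\Lambda_0}n,\qquad G=\rho^n(\Lambda^l-1).
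\]
From \eqref{eq:eig} we get $\Lambda'=\theta(\Lambda_0-\Lambda)$, and hence
\be\label{eq:G}
G'=(S-1)(\rho^n)',\qquad G(-\infty)=0 .
\ee
In both cases $S\ge F(\bar g)^l$. So Lemma \ref{lem:avg} and \eqref{eq:kappa} give
\be\label{eq:S}
S\ge1-C\delta_ie^{\beta t}\quad\mbox{for }t\ge0 .
\ee

\emph{Step 1: the initial value.} Let $w_*=(1+|y|^2)/2$. By Lemma \ref{lem:one}, on fixed balls $w-w_*$ tends to $0$ in $C^2$ and is $O(\delta_i)$ in $W^{2,2n}$. The same is then true of $\bar w-w_*$. As operators acting on $w$, the normalized $\sigma_l$-curvature and $F^l$ have the same linearization at $w_*$, and this linearization commutes with rotations. Therefore
\[
(S-1)/\delta_i\to l\bar P\quad\mbox{in }L^1_{loc}(\R^n),
\]
where $\bar P$ is the spherical average of $P$. For fixed $T$, \eqref{eq:G} now yields
\[
\frac{G(T)}{\delta_i}\to l\int_{-\infty}^T\bar P(e^t)\,(\sech^nt)'\,\ud t .
\]
Note that $Y_{n+1}=\tanh t$. By \eqref{eq:parts} and \eqref{eq:H}, the last integral converges as $T\to\infty$ to
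\[
B:=-nc_n\int PY_{n+1}\,\ud\omega=c_n\beta|h_q(\xi)| .
\]

\emph{Step 2: the nearly linear range.} Fix $\vartheta\in(0,1]$, and define $t_i\to\infty$ by $(2e^{-t_i})^n=\vartheta\delta_i$. In this step $o(1)$ refers to letting first $i\to\infty$ and then $T\to\infty$. We have $\rho(T)e^T=2+o(1)$ and $\theta(T)=-1+o(1)$.

Let $[T,t']\subset[T,t_i]$ be the largest interval on which $\theta\le0$ and $\rho\le3e^{-t}$. On this interval, \eqref{eq:G}, \eqref{eq:S} and $|\theta|<1$ give $G'\le C\delta_ie^{(\beta-n)t}$. Since $\beta<n$,
\be\label{eq:Gup}
G\le(lB+o(1))\,\delta_i\quad\mbox{on }[T,t'] .
\ee
As $(\ln(\rho e^t))'=1+\theta>0$, we also have $\rho^n\ge e^{-nt}\ge2^{-n}\vartheta\delta_i$ there. So \eqref{eq:Gup} gives $\Lambda\le C_\vartheta$, with $C_\vartheta$ independent of $T$. Consequently
\[
0<1+\theta\le1-\theta^2=\Lambda\rho^2\le9C_\vartheta e^{-2t}.
\]
Integrating, we obtain
\be\label{eq:boot}
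\theta=-1+o(1),\qquad\rho e^t=2+o(1)\quad\mbox{on }[T,t'] .
\ee
Hence $t'=t_i$ when $T$ and $i$ are large.

At $t=t_i$ we thus have $\rho^n=(1+o(1))\vartheta\delta_i$ and $W_-=2^\nu+o(1)$. Since $2\nu+2=n/k$,
\[
(4W_-W_+)^k=\rho^n\Lambda^k=\rho^n(1+G\rho^{-n})^{k/l}.
\]
Together with \eqref{eq:Gup}, this gives
\be\label{eq:Wplus}
\limsup_{i\to\infty}\delta_i^{-1}\big(2^{2+\nu}W_+(t_i)\big)^k\le\vartheta\,(1+lB/\vartheta)^{k/l}.
\ee

\emph{Step 3: the degenerate range.} Beyond $t_i$ we use only the monotonicity of $W_+$. Take $\vartheta=1$. For $t\ge t_i$,
\[
(\rho^\nu e^{\nu t})'=2\nu W_+e^{2\nu t}\le C\delta_i^{1/k}e^{2\nu t}.
\]
On $[0,t_i]$ we have $\rho\le3e^{-t}$. Integration gives $\rho^\nu\le C(e^{-\nu t}+\delta_i^{1/k}e^{\nu t})$ for all $t\ge0$. This is \eqref{eq:odeA}.

Finally, fix any $\vartheta\in(0,1]$. For large $i$ we have $\theta<0$ on $[1,t_i]$, by \eqref{eq:boot} and the convergence of $\theta$ to $-\tanh t$ on $[1,T]$. So $t_i^*>t_i$, and $W_+(t_i^*)\le W_+(t_i)$. Since
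\[
(2^{2+\nu}W_+)^k=2^{n/2}(1+\theta)^k(\rho e^{-t})^\gamma,
\]
estimate \eqref{eq:odeB} follows from \eqref{eq:Wplus}, with $C_*=2^{-n}\vartheta(1+lB/\vartheta)^{k/l}$. If $f=f_k$, then $l=k$ and this constant is $2^{-n}(\vartheta+kB)$. Letting $\vartheta\to0$ and using $2^{-n}kB\le m_q$ finishes the proof.
\end{proof}

\end{document}
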